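\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Shrinking balls, nodal sets, and tunnelling]{Shrinking balls, nodal sets, and the absence of exponential tunnelling for almost every metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For almost every $C^k$ metric on a closed manifold, with $k$ large, all high energy eigenfunctions satisfy $|\psi_\lambda|+|\nabla\psi_\lambda|\geq\lambda^{-N}$ at every point. No assumption is made on the curvature or on the geodesic flow. The exponential unique continuation bound thus becomes polynomial, on balls of every radius. We deduce polynomial bounds on the curvature and topology of nodal sets, and polynomial decay of waves damped on an arbitrary open set. The proof rests on a connectivity property of the Green function at an eigenvalue.
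\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a smooth closed connected manifold of dimension $d\geq2$. Given a Riemannian metric $g$, we fix a real orthonormal basis $(\psi_j)$ of $L^2(M,dv_g)$ with
$$-\Delta_g\psi_j=\lambda_j\psi_j,\qquad 0=\lambda_1<\lambda_2\leq\lambda_3\leq\cdots.$$
A basic question is how small $\psi_j$ can be on a ball. In negative curvature, Hezari and Rivi\`ere \cite{HR} proved that, along a subsequence of density one, balls of radius $(\log\lambda_j)^{-K}$, $K<\frac1{2d}$, carry a mass comparable to their volume (see also Han \cite{Han}). They applied this to $L^p$ norms and nodal sets, and pointed out the interest of reaching smaller radii.

We study the lower bound in this problem. For a typical metric, and at the price of a polynomial loss, it holds for every radius, every eigenfunction and every geometry.

\subsection{Lower bounds on eigenfunctions}

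We first say what typical means. Fix a finite atlas, and a compact subset of each chart, so that the interiors of these subsets cover $M$. Fix $0\leq\beta\in C_c^\infty(\R^d)$ with $\sum_{z\in\mathbb Z^d}\beta(\cdot-z)=1$. A \emph{bump of scale} $r=2^{-m}$ is a symmetric tensor given in one of the charts by
$$b=r\,\beta(x/r-z)\,dx^\mu dx^\nu,\qquad z\in\mathbb Z^d,\quad\mu\leq\nu,$$
whose support meets the chosen compact set. We take $m\geq m_0$, with $m_0$ large. These bumps form a family $\mathcal B_m$ of cardinality $O(r^{-d})$. Their supports have bounded overlap, and $\|b\|_{C^i}\leq C_ir^{1-i}$. We set
\begin{equation}\label{e:model}
g=g_0+H,\qquad H=\sum_{m\geq m_0}2^{-mk_m}\sum_{b\in\mathcal B_m}\xi_b\,b,
\end{equation}
where the $\xi_b$ are independent and uniform in $[-1,1]$. The series converges in $C^k$ if $k_m=k$, and in $C^\infty$ if $k_m\to\infty$.

\begin{theo}\label{t:main}
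There exists $k_0=k_0(d)$ with the following property. Let $k\geq k_0$, let $k_m=k$, and let $g_0$ be any symmetric $2$-tensor of class $C^k$. Then, almost surely on the event that $g$ is a Riemannian metric, there exists $N$ such that, for all large $j$,
\begin{equation}\label{e:main}
\min_{x\in M}\big(|\psi_j(x)|+|\nabla\psi_j(x)|\big)\geq\lambda_j^{-N}
\qquad\text{and}\qquad\lambda_{j+1}-\lambda_j\geq\lambda_j^{-N}.
\end{equation}
\end{theo}

The law of $H$ does not depend on $g_0$. Hence this property is \emph{prevalent} among $C^k$ metrics in the sense of \cite{HSY}, the usual meaning of ``almost every'' in a Banach space. In particular it holds on a dense set.

\begin{coro}\label{c:balls}
If \eqref{e:main} holds for all large $j$, there exists $N'$ such that, for all large $j$, all $x\in M$ and all $0<r\leq1$,
$$\int_{B(x,r)}\psi_j^2\,dv_g\geq\lambda_j^{-N'}r^{d+2},\qquad
\sup_{B(x,2r)}|\psi_j|\leq\lambda_j^{N'}\sup_{B(x,r)}|\psi_j|.$$
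\end{coro}

For smooth metrics, the exponent can be made to grow as slowly as one wishes.

\begin{theo}\label{t:smooth}
Let $g_0$ be a smooth metric and let $\Omega(\lambda)\to\infty$. One can choose $m_0$ and $k_m\to\infty$ so that $g$ is a smooth metric in a prescribed $C^\infty$ neighborhood of $g_0$ and, almost surely, \eqref{e:main} holds with $N=\Omega(\lambda_j)$ for all large $j$.
\end{theo}

\textbf{Background on lower bounds.} For a general metric and a fixed open set $U\neq\emptyset$, one has $\|\psi_j\|_{L^2(U)}\geq ce^{-C\sqrt{\lambda_j}}$, and the doubling constant is at most $Ce^{C\sqrt{\lambda_j}}$ \cite{DF,LR}. Both bounds are attained on the sphere. The known improvements for arbitrary $U$ use special geometries, such as flat tori \cite{Ja} and negatively curved surfaces \cite{DJ,DJN}. There the lower bound is a constant depending on $U$. We know of no earlier improvement of the exponential bound for typical metrics without a dynamical assumption.

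Uhlenbeck \cite{Uh} proved that a Baire generic metric has simple spectrum and that $0$ is a regular value of its eigenfunctions. See \cite{ADLT} for a recent extension. Those results are qualitative, and Theorem~\ref{t:main} makes both of these conclusions polynomial. Typical or random perturbations have also been used to improve \emph{upper} bounds, for the Weyl remainder in \cite{CG} and for sup norms in \cite{IV}.

\begin{rema}
Our exponent $N$ is very large and depends on $k$ and $g$. We prove neither equidistribution nor new $L^p$ upper bounds. The theorem covers metrics with stable closed geodesics, where eigenfunctions are expected to concentrate.
\end{rema}

\subsection{Nodal sets and damped waves}

\begin{coro}\label{c:nodal}
If \eqref{e:main} holds for all large $j$, there exists $N'$ such that, for all large $j$, the nodal set $\{\psi_j=0\}$ is an embedded hypersurface whose second fundamental form and total Betti number are at most $\lambda_j^{N'}$.
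\end{coro}

\begin{coro}\label{c:waves}
If \eqref{e:main} holds for all large $j$, there exists $\gamma>0$ with the following property. For every continuous $W\geq0$, $W\not\equiv0$, the solutions of $(\partial_t^2-\Delta_g+W\partial_t)u=0$ satisfy
$$\|\nabla u(t)\|_{L^2}+\|\partial_tu(t)\|_{L^2}\leq C_W(1+t)^{-\gamma}\big(\|u(0)\|_{H^2}+\|\partial_tu(0)\|_{H^1}\big).$$
\end{coro}

For general metrics the optimal rate is logarithmic \cite{Le}. A smooth metric with a nonresonant elliptic closed geodesic has $O(\lambda^{-\infty})$ quasimodes concentrated on it \cite{Ra}. These exclude polynomial decay when $W$ vanishes near that geodesic. So \eqref{e:main} cannot hold with a fixed $N$ for such a metric, which explains the form of Theorem~\ref{t:smooth}.

\subsection{Outline of the proof}

Let $G$ be the Green function at the eigenvalue $\lambda_j$, with its pole removed. Perturbing the metric near $q$ changes $\psi_j(p)$ at a rate which is, roughly, at least $|G(p,q)\psi_j(q)|$. If this rate is not too small, then $\psi_j(p)$ is unlikely to be very small. Lower bounds therefore pass from $q$ to $p$ with a polynomial loss.

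The main point is that any two points can be joined in a \emph{bounded} number of such steps. We prove this deterministic statement in Section~\ref{s:QE}, assuming that few eigenvalues lie very close to $\lambda_j$. Section~\ref{s:proof} verifies that assumption almost surely and concludes. Appendix~\ref{a:packet} contains a propagation estimate for metrics of finite regularity.

\section{Connectivity of the Green function}\label{s:QE}

Fix a smooth metric $\bar g$ and $\kappa\geq1$. We work in the convex set
$$\cG=\{g\in C^k:\ g\geq\kappa^{-1}\bar g,\ \|g\|_{C^k}\leq\kappa\}.$$
Constants $c,C$ may depend on $k$ and $\kappa$. Exponents denoted $C_d$ depend only on $d$. We choose $a>0$ small, then $\eps>0$ much smaller, then $k_0$ large, all depending only on $d$, with $1/\eps$ and $a/\eps$ integers. We assume $k\geq k_0$.

Let $\lambda=\hbar^{-2}$ be a large simple eigenvalue with normalized eigenfunction $\psi$. Put
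$$P=-\hbar^2\Delta_g,\qquad G=\sum_{\lambda_i\neq\lambda}\frac{\psi_i\otimes\psi_i}{\hbar^2\lambda_i-1}.$$
The kernel $G(x,y)$ is symmetric, and continuous off the diagonal. We call $x$ and $y$ \emph{neighbors} if $d_g(x,y)>\hbar$ and $|G(x,y)|>\hbar$. A \emph{step} goes from a point to one of its neighbors.

\begin{prop}\label{p:connect}
There exist $D$ and $\hbar_0>0$, depending only on $k$ and $\kappa$, such that the following holds for $g\in\cG$ and $\hbar\leq\hbar_0$. Suppose that
\begin{equation}\label{e:H}
\#\{i:\ |\lambda_i-\lambda|\leq\hbar^{(1-3\eps/4)k}\}\leq n:=\lfloor\hbar^{-3d\eps}\rfloor.
\end{equation}
Then any two points of $M$ can be joined in at most $D$ steps.
\end{prop}

\subsection{Preliminaries}

Fix a constant $t_0>0$, small compared with the charts and the injectivity radius, and set
$$\theta=\hbar^{\eps/10},\qquad R=t_0\hbar^{-a},\qquad J=10(1-a)/\eps .$$
Then $J$ is an integer and $\hbar R=t_0\theta^J$. We write $\|f\|_\pm=\|(1+P)^{\pm d}f\|_{L^2}$. These are semiclassical Sobolev norms of order $\pm2d$. We shall use the spectral cluster bound
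\begin{equation}\label{e:weyl}
\sum_{|\sqrt{\lambda_i}-\tau|\leq1}\psi_i(x)^2\leq C\tau^{d-1}\qquad(\tau\geq1),
\end{equation}
which holds uniformly for metrics bounded in $C^2$ \cite{Sm}.

By \emph{wavelength coordinates} at $y$ we mean an affine image of a chart in which $y=0$ and $g(y)=\hbar^2\sum dx_\mu^2$. In these coordinates $P=-\Delta+\cR$, where $\Delta$ is flat and $\cR$ has order two. The coefficients of $\cR$, and their derivatives of order less than $k$, are $O(\hbar(1+|x|))$.

The outgoing fundamental solution of $-\Delta-1$ is $\cE(x)=e(|x|)$, where $e(\zeta)$ is a constant multiple of $\zeta^{1-d/2}H^{(1)}_{d/2-1}(\zeta)$. For some $c_0\neq0$,
\begin{equation}\label{e:hankel}
e(\zeta)=(c_0+o(1))\,\zeta^{-(d-1)/2}e^{i\zeta},\qquad|\zeta|\to\infty,\quad|\arg\zeta|\leq3\pi/4.
\end{equation}
Finally, $\chi\geq0$ denotes a smooth radial cutoff, equal to $1$ on the unit ball and supported in the ball of radius $2$.

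\subsection{Neighbors on every small sphere}

A \emph{unit jet} at $y$ is a distribution $\ell(f)=\alpha_0f(0)+\sum\alpha_\mu\partial_\mu f(0)$ in wavelength coordinates, with $\alpha\in\R^{d+1}$ and $|\alpha|=1$. We write $G_\ell=G\ell$, so that
\begin{equation}\label{e:green}
(P-1)G_\ell=\ell-\ell(\psi)\psi.
\end{equation}

\begin{lemm}\label{l:sphere}
For every unit jet $\ell$ at $y$ and every $2\leq\rho\leq R$, one has $|G_\ell|>1$ at some point of the shell $\rho\leq|x|\leq\rho+1$. In particular, this shell contains a neighbor of $y$.
\end{lemm}

\begin{proof}
The function $\Phi_0=\alpha_0\cos x_1+\sum\alpha_\mu\sin x_\mu$ satisfies $(\Delta+1)\Phi_0=0$ and $\ell(\Phi_0)=1$. The operator $\mathcal Tf=\cE*(\mathbf 1_{B_{4R}}\cR f)$ has norm at most $\hbar R^{C_d}\leq\hbar^{1/2}$ on $H^2(B_{4R})$. Hence $\Phi=(1+\mathcal T)^{-1}\Phi_0$ solves $(P-1)\Phi=0$ in $B_{4R}$. By interior estimates, $\Phi-\Phi_0=o(1)$ in $C^1(B_{3R})$.

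Take a cutoff $\chi_1$ equal to $1$ for $|x|\leq\rho$ and to $0$ for $|x|\geq\rho+1$, and pair \eqref{e:green} with $\chi_1\Phi$. By \eqref{e:weyl}, the last term contributes $O(\hbar^{1-d}(\hbar R)^d)=o(1)$. Thus
$$\tfrac12\leq\Big|\int G_\ell\,[P,\chi_1]\Phi\,dv_g\Big|\leq C\hbar^dR^{d-1}\sup_{\rho\leq|x|\leq\rho+1}|G_\ell|.\qedhere$$
\end{proof}

\subsection{Neighbors in many cells}

For a unit vector $\omega$ at $y$, define, in wavelength coordinates,
$$\varphi(x)=\chi(x/R^{1/2})e^{i\omega\cdot x},\qquad v_s=e^{-is(P-1)/\hbar}\varphi.$$
The next lemma is proved in Appendix~\ref{a:packet}.

\begin{lemm}\label{l:packet}
For $\hbar R^{1/2}/\theta\leq|s|\leq t_0$, there is a function $w_s$ supported in $B(\exp_y(2s\omega),C\theta|s|)$ such that $\|w_s\|_{L^2}\leq1$ and $\|v_s-w_s\|_+\leq\hbar^{(1-\eps/2)k}$.
\end{lemm}

This error is not small enough to be paired with $G$ itself. We shall first remove the eigenvalues counted in \eqref{e:H}, by combining $n+1$ sources.

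\begin{lemm}\label{l:cells}
Assume \eqref{e:H}. Let $y\in M$ and $\hbar R\leq t\leq t_0$. Then $B(y,t)$ contains at least $c\theta^{-d}$ points, $4\theta t$-separated, which can be reached from $y$ in two steps.
\end{lemm}

\begin{proof}
\emph{The sources.} Lemma~\ref{l:sphere} gives neighbors $y_0,\dots,y_n$ of $y$ whose wavelength coordinates satisfy $|y_i|\leq R^{1/4}$ and $|y_i-y_{i'}|\geq R^{1/5}$ for $i\neq i'$. Choose $\phi=\sum c_i\delta_{y_i}$, with $\max|c_i|=1$, orthogonal to all eigenfunctions counted in \eqref{e:H}. Then $u=G\phi$ satisfies
\begin{equation}\label{e:u}
(P-1)u=\phi,\qquad\|u\|_-\leq\hbar^{-(1-3\eps/4)k-C_d}.
\end{equation}

Every cap of radius $\theta$ in $S^{d-1}$ contains a direction $\omega$ with
\begin{equation}\label{e:cap}
\Big|\sum c_ie^{i\omega\cdot y_i}\Big|\geq\tfrac12 .
\end{equation}
To see this, say $|c_0|=1$, and average $\sum c_ie^{i\omega\cdot(y_i-y_0)}$ against a smooth probability density on the cap. By stationary phase, the terms $i\neq0$ contribute $O(n\theta^{-C_d}R^{-1/10})=o(1)$.

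\emph{The test function.} Fix such an $\omega$, fix $s\in[t/8,t/4]$, and put
$$\Phi=\hbar^{-1}\int_{-s}^sv_{s'}\,ds',\qquad\text{so that}\qquad(P-1)\Phi=i(v_s-v_{-s}).$$
By Lemma~\ref{l:packet}, the times $|s'|\geq\hbar R^{1/2}/\theta$ contribute $o(1)$ to $\Phi(y_i)$. For $s'=\hbar\sigma$ with $|\sigma|\leq R^{1/2}/\theta$, Duhamel's formula in the norm $\|\cdot\|_+$ shows that $v_{s'}$ is uniformly within $\hbar R^{C_d}$ of the flat evolution of $\varphi$. By Fourier transform, the latter equals
$$e^{i\omega\cdot x}\chi\big((x-2\sigma\omega)/R^{1/2}\big)+O(|\sigma|/R).$$
Integrating in $\sigma$, we find an absolute constant $c_1>0$ such that
$$\Phi(y_i)=c_1R^{1/2}e^{i\omega\cdot y_i}+O(R^{1/4}+\theta^{-2}).$$
Together with \eqref{e:u} and \eqref{e:cap}, this gives
$$\Big|\int u\,(v_s-v_{-s})\,dv_g\Big|=\Big|\sum c_i\Phi(y_i)\Big|\geq1.$$
Replacing $v_{\pm s}$ by $w_{\pm s}$ changes the integral by $O(\hbar^{\eps k/4-C_d})=o(1)$. Hence $|u(z)|\geq c$ at some point $z$ within $C\theta t$ of $\exp_y(2s\omega)$ or of $\exp_y(-2s\omega)$. For some $i$ we then have $|G(z,y_i)|\geq c/(n+1)>\hbar$, so $z$ is a neighbor of $y_i$.

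\emph{Counting.} Let the cap run through $c\theta^{1-d}$ disjoint caps, and let $s$ run through $c\theta^{-1}$ values which are $\theta t$-separated. A ball of radius $4\theta t$ contains the points $z$ of only boundedly many of these pairs. The lemma follows.
\end{proof}

\subsection{Neighbors on a set of positive volume}

At the scale $\hbar R$, analytic continuation lets us pass from separated points to volume.

\begin{lemm}\label{l:volume}
Let $y_1,\dots,y_L$ be $4\hbar R$-separated, where $L=\lceil R^{-1}(\hbar R)^{-d}\rceil$. Then, in one of the balls $B(y_i,\hbar R)$, the neighbors of these points fill a volume at least $c(\hbar R)^d$.
\end{lemm}

\begin{proof}
\emph{Reduction to flat space.} By \eqref{e:weyl}, $P$ has at most $CR^{-d-2}\hbar^{-d}<L$ eigenvalues within $R^{-d-2}$ of $1$. Choose $\phi=\sum c_i\delta_{y_i}$ orthogonal to their eigenfunctions, with $\sum c_i^2=1$, and let $u=G\phi$. Sobolev embedding on disjoint balls of radius $\hbar$ gives $\|\phi\|_-\leq C\hbar^{-d/2}$. Hence $\|u\|_-\leq C\hbar^{-d/2}R^{d+2}$.

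Let $\|u\|_{-,i}$ be the norm of $u$ against test functions supported in $B(y_i,\hbar R)$. Since $(1+P)^d$ is local, $\sum\|u\|_{-,i}^2\leq\|u\|_-^2$. The indices with $c_i^2\geq1/(2L)$ carry at least half of $\sum c_i^2$. So there is an index $i$ with
$$c_i^2\geq\frac1{2L},\qquad\|u\|_{-,i}\leq C\hbar^{-d/2}R^{d+2}|c_i|.$$
In wavelength coordinates at $y_i$, the distribution $U=\hbar^du/c_i$ solves $(-\Delta-1+\cR)U=\delta_0$ in $B_{3R/4}$, with $H^{-2d}$ norm at most $R^{C_d}$. By interior estimates, its $C^2$ norm on $1\leq|x|\leq R/2$ is at most $R^{C_d}$. With $\chi_1=\chi(4x/R)$,
$$\chi_1U=\cE+w-\cE*(\chi_1\cR U),\qquad w:=-\cE*[\Delta,\chi_1]U.$$
Since $\cE$ is locally integrable and smooth away from $0$, we get
\begin{equation}\label{e:flat}
U=\cE+w+O(\hbar R^{C_d})\qquad\text{for }R/32\leq|x|\leq R/8.
\end{equation}

\emph{Continuation along a line.} Fix $\omega\in S^{d-1}$. Let $|x'|\geq R/4$ and $z\in\mathbb C$, $|z|\leq R/8$. The number $\zeta=\big(\sum_\mu(z\omega_\mu-x'_\mu)^2\big)^{1/2}$ is holomorphic in $z$, and
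$$|\zeta|\geq R/8,\qquad|\arg\zeta|\leq\pi/6,\qquad|\Im\zeta|\leq|\Im z|.$$
By \eqref{e:hankel}, $w(z\omega)$ extends holomorphically to this disc, with bound $R^{C_d}e^{|\Im z|}$. Let
$$\Sigma_+=\{R/32\leq|z|\leq R/8,\ -3\pi/4\leq\arg z\leq0\},$$
and let $\Sigma_-$ be its reflection in the imaginary axis. The functions
$$F_\pm(z)=e^{-iz}\big(e(\pm z)+w(z\omega)\big)$$
are holomorphic and bounded by $R^{C_d}$ on $\Sigma_\pm$. At the common interior point $z_0=-iR/16$, \eqref{e:hankel} gives
\begin{equation}\label{e:jump}
|F_+(z_0)-F_-(z_0)|=e^{-R/16}\,|e(-iR/16)-e(iR/16)|\geq cR^{-(d-1)/2}.
\end{equation}

Suppose that $|U|\leq\hbar^{1/2}$ on at least half of each of the two segments $\pm[R/32,R/8]\omega$. By \eqref{e:flat}, $|F_\pm|\leq2\hbar^{1/2}$ on half of the real side of $\Sigma_\pm$. Seen from $z_0$, such a set has harmonic measure at least an absolute constant $\alpha>0$. The two-constants theorem gives $|F_\pm(z_0)|\leq\hbar^{\alpha/2}R^{C_d}$. This contradicts \eqref{e:jump}, because $a$ is small.

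Integrating over $\omega$, we find that $|u|>\hbar^{1/2-d}|c_i|$ on a subset of $B(y_i,\hbar R)$ of volume at least $c(\hbar R)^d$, at distance more than $\hbar$ from all the sources. Since $\sum_{i'}|c_{i'}|\leq2L|c_i|$ and $L\leq\hbar^{-d}$, each point of this set is a neighbor of some $y_{i'}$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:connect}}

Start from any $y$ and apply Lemma~\ref{l:cells} with $t=t_0$. Apply it again at each point obtained, with $t=t_0\theta$, and continue. Points with different parents are at least $2t$ apart. After $J$ rounds we have at least $c(\hbar R)^{-d}$ points, $4\hbar R$-separated, within $2J$ steps of $y$.

By Lemma~\ref{l:volume}, their neighbors fill a fixed proportion of all but $L=o((\hbar R)^{-d})$ of the surrounding balls of radius $\hbar R$. So the points within $2J+1$ steps of $y$ fill a volume at least $c_2>0$, uniformly in $y$ and $\hbar$.

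Being neighbors is an open condition, and every point has a neighbor. Hence the components of the neighbor graph are open, and the graph is connected because $M$ is. We finish with the classical bound on diameter in terms of minimum degree \cite{EPPT}. On a shortest path, take every $(4J+3)$-th vertex. The sets reached from these vertices in at most $2J+1$ steps are disjoint. So there are at most $\operatorname{vol}(M)/c_2$ such vertices, which bounds the length of the path. \qed

\section{Proof of the main results}\label{s:proof}

Both theorems follow from an estimate at a single index. The metric $g$ is given by \eqref{e:model}, with all $k_m\geq k_0$.

\begin{prop}\label{p:prob}
For every $k\geq k_0$ and $\kappa\geq1$, there exist $N$ and $j_0$, independent of $g_0$ and $(k_m)$, with the following property. Let $j\geq j_0$, and suppose that $k_m\leq k+1$ whenever $2^m\leq j^N$. Then the probability that $g\in\cG$ and \eqref{e:main} fails is at most $j^{-2}$.
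\end{prop}

We fix a large $j$ and write $\psi=\psi_j$, $\hbar=\lambda_j^{-1/2}$ and $h=j^{-1/d}$. By the min-max principle, the random number $\hbar$ is comparable to $h$ on $\cG$. We shall only use bumps whose scale $r$ is at least a fixed power of $h$. As $N$ is chosen last, we may assume that their coefficients in \eqref{e:model} have density at most $r^{-k-1}$.

\subsection{Varying the metric}

Let $b$ be a bump, $g_t=g+tb$ and $f_t=(dv_g/dv_{g_t})^{1/2}$. The operator $-\Delta_{g_t}$ is unitarily equivalent to the operator on $L^2(dv_g)$ with form
$$Q_t(u,v)=\int\langle d(f_tu),d(f_tv)\rangle_{g_t}\,dv_{g_t}.$$
This form is holomorphic in $|t|\leq c$. Its first two derivatives in $t$ are bounded by $C\|u\|_{H^1(\supp b)}\|v\|_{H^1(\supp b)}$. We denote by $\dot Q_b$ the first derivative at $t=0$.

If $-\Delta_gu=\mu_1u$ and $-\Delta_gv=\mu_2v$ near $\supp b$, integration by parts gives Hadamard's formula
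\begin{equation}\label{e:hadamard}
\dot Q_b(u,v)=-\int\langle b,T_\mu(u,v)\rangle\,dv_g,\qquad\mu=\tfrac12(\mu_1+\mu_2),
\end{equation}
where
$$T_\mu(u,v)=\tfrac12(\nabla u\otimes\nabla v+\nabla v\otimes\nabla u)-\tfrac12\big(\langle\nabla u,\nabla v\rangle-\mu uv\big)g^{-1}.$$
The trace of $T_\mu$ on a $2$-plane containing both gradients is $\mu uv$. Hence, for arbitrary real $u$ and $v$,
\begin{equation}\label{e:trace}
|T_\mu(u,v)|\geq\tfrac12\mu|uv|.
\end{equation}
We also note that bumps detect tensors. If $T$ has Lipschitz norm at most $\Lambda$ on $B(q,Cr)$ and $r\leq c|T(q)|/\Lambda$, then some bump of scale $r$ supported in this ball satisfies
\begin{equation}\label{e:detect}
\Big|\int\langle b,T\rangle\,dv_g\Big|\geq cr^{d+1}|T(q)|.
\end{equation}

\subsection{Separating the eigenvalues}

For $0<\eta\leq1$, let $V_\eta$ be the span of the eigenfunctions with $|\lambda_i-\lambda_j|\leq\eta$. The next lemma says that a cluster which can be split at first order is unlikely. Splitting of clusters was used to prove level spacing estimates for random Schr\"odinger operators in \cite{DE}.

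\begin{lemm}\label{l:split}
Let $b$ be a bump of scale $r$ and let $0<\sigma\leq1$. The probability that $g\in\cG$ and that $V_\eta$ contains unit vectors $u_\pm$ with $\dot Q_b(u_+,u_+)-\dot Q_b(u_-,u_-)\geq\sigma$ is at most $h^{-C_d}\eta\,\sigma^{-2}r^{-k-1}$.
\end{lemm}

\begin{proof}
Put $\tau=8\eta/\sigma$. We may assume that $\tau$ is small, since otherwise the bound exceeds $1$. Freeze all coefficients except the coefficient $t$ of $b$. The values of $t$ for which $g\in\cG$ form an interval $I\subset[-1,1]$.

For $i\leq j$, let $S_i(t)=\lambda_1+\dots+\lambda_i$. By Ky Fan's principle, $S_i$ is the minimum of the trace of the form over orthonormal families of $i$ functions. With $C_*=Ch^{-d-2}$, testing on $\psi_1,\dots,\psi_i$ shows that $S_i$ is $C_*$-Lipschitz near $I$ and that
$$D_i(t):=C_*\tau^2+2S_i(t)-S_i(t+\tau)-S_i(t-\tau)\geq0\qquad(t\in I).$$
The integral of the second difference reduces to two boundary terms, each at most $C_*\tau^2$. Thus $\int_ID_i\leq4C_*\tau^2$.

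Suppose that the event occurs at $t$, and let $i$ be the first index in $V_\eta$. Test $S_i(t\pm\tau)$ on $\psi_1,\dots,\psi_{i-1},u_\mp$. This gives $D_i(t)\geq\sigma\tau-4\eta=\sigma\tau/2$. By Markov's inequality, such $t$ form a set of measure at most $8jC_*\tau/\sigma$.
\end{proof}

\begin{lemm}\label{l:gap}
There exists $K_0=K_0(k,d)$ such that, outside an event of probability $O(j^{-3})$, if $g\in\cG$ then \eqref{e:H} holds and $|\lambda_i-\lambda_j|>h^{K_0}$ for all $i\neq j$.
\end{lemm}

\begin{proof}
\emph{The gap.} Suppose that $\psi'=\psi_i$, $i\neq j$, belongs to $V_\eta$. Let $\mu$ be the mean of the two eigenvalues. By \eqref{e:hadamard},
\begin{align*}
\dot Q_b(\psi,\psi')&=-\int\langle b,T_\mu(\psi,\psi')\rangle\,dv_g,\\
\dot Q_b(\psi,\psi)-\dot Q_b(\psi',\psi')&=-\int\langle b,T_\mu(\psi+\psi',\psi-\psi')\rangle\,dv_g+O(\eta).
\end{align*}
At a maximum point of $|\psi|$ we have $2|\psi\psi'|+|\psi^2-\psi'^2|\geq\psi^2\geq c$. By \eqref{e:trace}, one of the two tensors has norm at least $c$ there. Both have Lipschitz norm at most $h^{-C_d}$.

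Take $\eta=h^{K_0}$ with $K_0$ large. By \eqref{e:detect}, the event of Lemma~\ref{l:split} occurs for some bump, with $r$ and $\sigma$ of the order of fixed powers of $h$, independent of $K_0$. Summing over these bumps gives a probability at most $j^{-3}$ if $K_0$ is large enough.

\emph{The cluster.} Now take $r\asymp h^{1-\eps}$ and $\eta=h^{(1-7\eps/8)k}$. The tensor $T=T_{\lambda_j}(\psi,\psi)$ satisfies $\int\langle g,T\rangle\,dv_g=\lambda_j$ and $\int|T|\,dv_g\leq C\lambda_j$. Up to a uniform error $O(r)$, the tensor $g$ is a combination of bumps of scale $r$ with coefficients $O(1/r)$. Hence one of these bumps satisfies $|\dot Q_b(\psi,\psi)|\geq ch^{d+1}$.

Put $i_0=(2d+3)/\eps$, and take an $h^{1+\eps}$-net of $\supp b$ with $O(h^{-2d\eps})$ points. If $\dim V_\eta>Ch^{-2d\eps}$, some unit vector $u\in V_\eta$ vanishes at each net point, together with its derivatives of order at most $i_0$. Since $k\geq k_0$, elliptic regularity gives $\|u\|_{C^{i_0+1}}\leq Ch^{-i_0-1-d}$. By Taylor's formula, $|u|+|\nabla u|\leq Ch^{d+2}$ on $\supp b$. So $\dot Q_b(u,u)=O(h^{2d+4})$.

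Lemma~\ref{l:split} now applies with $\sigma=h^{d+2}$. After summing over $b$, the probability is at most $h^{-C_d}\eta r^{-k-1}\leq Ch^{\eps k/8-C_d}\leq j^{-3}$. Finally, $\dim V_\eta\leq Ch^{-2d\eps}$ implies \eqref{e:H} for large $j$.
\end{proof}

We denote by $\cG_j$ the set of $g\in\cG$ satisfying both conclusions of Lemma~\ref{l:gap}. For such $g$ we have $\|G\|\leq Ch^{-K_0-2}$. By \eqref{e:green} and interior estimates, there exists $A=A(k,d)$ such that, for every unit jet $\ell$ at any point $p$,
\begin{equation}\label{e:lip}
\|G_\ell\|_{C^2(M\setminus B(p,\hbar/8))}\leq h^{-A}.
\end{equation}

\subsection{Small values are unlikely}

We write $\partial_b$ for the derivative with respect to the coefficient of $b$. A bump is \emph{away from} $p$ if its support does not meet $B(p,\hbar/4)$.

\begin{lemm}\label{l:derivative}
For every $K>0$ there exists $K_1$ with the following property. Let $g\in\cG_j$, let $\ell$ be a unit jet at $p$, and let $d_g(p,q)\geq\hbar/2$. Suppose that
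$$|G_\ell(q)|\geq\hbar/2,\qquad|\psi(q)|\geq h^K,\qquad|\ell(\psi)|\leq h^{2K_1}.$$
Then $|\ell(\partial_b\psi)|\geq h^{K_1}$ for some bump $b$ away from $p$, of scale at least $h^{K_1}$.
\end{lemm}

\begin{proof}
For $b$ away from $p$, first order perturbation theory gives $\ell(\partial_b\psi)=-\hbar^2\dot Q_b(\psi,G_\ell)$. Using \eqref{e:green} in the integration by parts leading to \eqref{e:hadamard}, we get
$$\ell(\partial_b\psi)=\hbar^2\int\langle b,T_{\lambda_j}(\psi,G_\ell)\rangle\,dv_g+O(|\ell(\psi)|).$$
By \eqref{e:trace}, the tensor has norm at least $h^K$ at $q$. By \eqref{e:lip}, its Lipschitz norm near $q$ is at most $h^{-A-C_d}$. Apply \eqref{e:detect} with $r\asymp h^{K+A+C_d+2}$, and take $K_1$ large.
\end{proof}

\begin{lemm}\label{l:small}
Fix $p\in M$. Let $F\in\R^E$ be either $\psi(p)$, with $E=1$, or the $1$-jet of $\psi$ at $p$ in a fixed chart, with $E=d+1$. For every $K_1$ there exists $K_2$ such that, for all $\nu>0$, the following event has probability at most $h^{-K_2}\nu^E$: one has $g\in\cG_j$, $|F|\leq\nu$, and
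$$|\det(\partial_{b_1}F,\dots,\partial_{b_E}F)|\geq h^{K_1}$$
for some bumps $b_1,\dots,b_E$ away from $p$, of scales at least $h^{K_1}$.
\end{lemm}

\begin{proof}
There are polynomially many choices of bumps, so we may fix one. Freeze all other coefficients, and let $X\subset[-1,1]^E$ be the set of values of the remaining ones for which the event occurs.

Let $t\in X$. Because of the gap, analytic perturbation theory \cite[Chapter VII]{Ka} extends the normalized eigenvector holomorphically to a polydisc around $t$ of radius $h^{K_0+3}$. Its $H^1$ norm there is $O(h^{-1})$. Near $p$ it solves an eigenvalue equation for the unperturbed metric. Hence $F$ extends holomorphically, with bound $h^{-C_d}$.

By Cauchy's estimates and the determinant condition, there exists $K_3$ such that $|dF(t)^{-1}|\leq h^{-K_3}$, and $|d^2F|\leq h^{-K_3}$ within distance $h^{3K_3}$ of $t$. If $t'\in X$ lies within this distance, then
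$$2\nu\geq|F(t')-F(t)|\geq\tfrac12h^{K_3}|t'-t|.$$
So each cube of diameter $h^{3K_3}$ meets $X$ in a set of measure $O((h^{-K_3}\nu)^E)$. The number of cubes and the density of $t$ are polynomially bounded, which proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{p:prob}}

\subsubsection{A lower bound on a net}

Fix a deterministic $h^{A+2}$-net $\Gamma\subset M$ of polynomial cardinality. Given $K$, take $K_1$ from Lemma~\ref{l:derivative}, and apply Lemma~\ref{l:small} with $E=1$ and $\nu=h^{K'}$ at each point of $\Gamma$. If $K'\geq\max(K,2K_1)$ is large enough, then, outside an event of probability $j^{-3}$, the following holds when $g\in\cG_j$. For all $p\in\Gamma$ and $q\in M$ with $d_g(p,q)\geq\hbar/2$ and $|G(p,q)|\geq\hbar/2$,
\begin{equation}\label{e:step}
|\psi(q)|\geq h^K\quad\Longrightarrow\quad|\psi(p)|\geq h^{K'}.
\end{equation}
We use this for the first $D$ iterates of $K\mapsto K'$, starting from $K=1$, and call $K_*$ the last exponent.

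Let $q_0$ be a maximum point of $|\psi|$, so that $|\psi(q_0)|\geq h$. By Proposition~\ref{p:connect}, $q_0$ is joined to any $p\in\Gamma$ in at most $D$ steps. Move the intermediate points to nearest points of $\Gamma$. By \eqref{e:lip} and the symmetry of $G$, consecutive points still satisfy the conditions of \eqref{e:step}. Hence, outside an event of probability $O(j^{-3})$, if $g\in\cG$ then $g\in\cG_j$ and
\begin{equation}\label{e:net}
|\psi(q)|\geq h^{K_*}\qquad\text{for all }q\in\Gamma.
\end{equation}

\subsubsection{A lower bound at every point}

Let $K_1$ correspond to $K_*$ in Lemma~\ref{l:derivative}. Let $\nu=h^{K}$ with $K$ large, and fix a $\nu$-net $\Gamma'$ with $O(\nu^{-d})$ points. Suppose that $g\in\cG_j$ satisfies \eqref{e:net} and that $|\psi|+|\nabla\psi|\leq\nu$ somewhere. Then the $1$-jet $F$ of $\psi$ at some $p\in\Gamma'$ satisfies $|F|\leq h^{-C_d}\nu$.

Let $\ell$ be any unit jet at $p$. Lemma~\ref{l:sphere} with $\rho=2$ and \eqref{e:lip} give $q\in\Gamma$ with $d_g(p,q)\geq\hbar$ and $|G_\ell(q)|\geq1/2$. By \eqref{e:net} and Lemma~\ref{l:derivative}, $|\ell(\partial_b\psi)|\geq h^{K_1}$ for some bump $b$ away from $p$, of scale at least $h^{K_1}$.

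Choose $d+1$ bumps successively in this way, each time taking $\ell$ to annihilate the previous variations $\partial_b\psi$. The resulting determinant is at least $h^{(d+2)K_1}$. By Lemma~\ref{l:small}, summed over $\Gamma'$, the situation we assumed has probability at most
$$C\nu^{-d}\,h^{-K_2}(h^{-C_d}\nu)^{d+1}.$$
Here $K_2$ does not depend on $K$, so this is at most $j^{-3}$ for large $K$. The gap in \eqref{e:main} is part of the definition of $\cG_j$. This proves the proposition. \qed

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Apply Proposition~\ref{p:prob} and the Borel--Cantelli lemma for every integer $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:smooth}]
Take $k_*\geq k_0$ and $m_0$ so large that $g$ lies in the prescribed neighborhood, with $g\geq g_0/2$, whenever all $k_m\geq k_*$. We construct integers $m_0=\mu_{k_*}<\mu_{k_*+1}<\cdots$ and set $k_m=k$ for $\mu_k\leq m<\mu_{k+1}$.

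Once $\mu_{k_*},\dots,\mu_k$ are chosen, $\|g\|_{C^k}$ has a deterministic bound independent of later choices. Proposition~\ref{p:prob} then provides an exponent $N_k$ and a threshold $j_k$. Increase $j_k$ so that $j_k>j_{k-1}$ and $\Omega(\lambda_j)\geq N_k$ for $j\geq j_k$.

The number $j_{k+1}$ is known before $\mu_{k+2}$ is chosen. So we can require $2^{\mu_{k+2}}>j_{k+1}^{N_k}$. The proposition then applies to every $j\in[j_k,j_{k+1})$, and the Borel--Cantelli lemma concludes.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{c:balls} and~\ref{c:nodal}]
For large $j$ we have $\|\psi_j\|_{C^2}\leq\lambda_j^d$. Put $r_j=\lambda_j^{-N-d-1}$. On a ball of radius $r\leq2r_j$, the affine Taylor polynomial of $\psi_j$ has size at least $cr\lambda_j^{-N}$ and dominates the remainder. This gives Corollary~\ref{c:balls} for $r\leq r_j$. Larger radii follow by inclusion.

On the nodal set, $|\nabla\psi_j|\geq\lambda_j^{-N}$. So its second fundamental form is $O(\lambda_j^{N+d})$, and its intersection with each ball of radius $r_j$ lies in a Lipschitz graph. Its volume is therefore polynomially bounded. So is its total absolute curvature in a fixed Euclidean embedding of $M$. By the Chern--Lashof inequality \cite{CL}, a constant multiple of the latter bounds the sum of the Betti numbers.
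\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:waves}]
Let $B$ be a ball on which $W\geq c$, let $|\tau|$ be large, and let $\lambda_j$ be the eigenvalue closest to $\tau^2$. Write $u=\alpha\psi_j+u'$ with $u'\perp\psi_j$. The gap controls $u'$, and Corollary~\ref{c:balls} then controls $\alpha$. For some $N_1$ independent of $W$, we get
$$\|u\|\leq C|\tau|^{N_1}\big(\|(\Delta_g+\tau^2)u\|+\|u\|_{L^2(B)}\big).$$
If $(-\Delta_g-\tau^2+i\tau W)u=f$, then $|\tau|\int W|u|^2\leq\|f\|\|u\|$. The two inequalities give $\|u\|\leq C|\tau|^{2N_1+1}\|f\|$.

We now use the Borichev--Tomilov theorem \cite{BT}, in the form of \cite[Proposition 2.4]{AL}. If no eigenfunction vanishes on $\{W>0\}$, a bound $\|u\|\leq C|\tau|^{1/\gamma-1}\|f\|$ for large real $|\tau|$ implies the stated decay. The first condition holds by unique continuation.
\end{proof}

\appendix

\section{Wave packets for metrics of finite regularity}\label{a:packet}

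We prove Lemma~\ref{l:packet}. As is usual for rough coefficients \cite{Bo,Sm}, we smooth the metric. We do so at a scale only slightly larger than the wavelength, in order to lose only a small fraction of the exponent $k$. The two signs of $s$ are treated alike, so let $s>0$.

\subsection{Smoothing and rescaling}

Use affine coordinates with $y=0$ and $g(0)=I$. Let $g'$ be the convolution of $g$, at scale $\hbar/\theta^2$, with a smooth compactly supported kernel of integral one whose moments of orders $1,\dots,k$ vanish. Then
$$\|g-g'\|_{C^1}\leq C\eta_0,\qquad\eta_0:=(\hbar/\theta^2)^{k-1}=\hbar^{(1-\eps/5)(k-1)}.$$
Divide space and time by $s$, and call the new variables $X$ and $\tau\in[0,1]$. The semiclassical parameter becomes $\tilde h=\hbar/s\leq\theta R^{-1/2}\leq\theta^4$. On $\R^d$, put
$$\tilde g(X)=I+\chi(X/10)\big(g'(sX)-I\big),\qquad\tilde P=-\tilde h^2\Delta_{\tilde g},\qquad\mathcal U(\tau)=e^{-i\tau(\tilde P-1)/\tilde h}.$$
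The metric $\tilde g$ is bounded in $C^k$, and $|\partial^\alpha\tilde g|\leq C_\alpha(\theta^2/\tilde h)^{|\alpha|}$ for all $\alpha$. Let $\tilde v(\tau)$ be the evolution under $\mathcal U$ of the rescaled function $\varphi$, normalized in $L^2$.

\subsection{Nested cutoffs}

Let $\rho(\tau)$ be the Hamiltonian trajectory of $\tilde P$ starting at $(0,\omega)$. For $m\geq1$, let $A_m(\tau)$ be the left $\tilde h$-quantization of $\chi\big((\cdot-\rho(\tau))/(\Lambda^m\theta)\big)$. The constant $\Lambda\geq4$ is large compared with the Lipschitz constant of the flow. We need three facts.

\begin{enumerate}
\item[(a)] $(1-A_m(0))\tilde v(0)=O(\hbar^\infty)$. Indeed, $\tilde v(0)$ is supported in $|X|\leq2\theta$, and its momentum is concentrated near $\omega$ at scale $R^{-1/2}\leq\theta^2$.

\item[(b)] $\|(1-A_{m+1}(\tau))\,\mathcal U(\tau-\tau')A_m(\tau')\|\leq C\tilde h\theta^{-2}$, and the operator
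$$B_m=\tilde h^{-1}[\tilde hD_\tau+\tilde P,A_m]$$
has norm $O(\theta^{-1})$. These are Egorov's theorem and the commutator estimate at first order, for symbols varying at scale $\theta\geq\tilde h^{1/4}$ \cite[Chapters 4 and 11]{Zw}. They involve a number of derivatives of $\tilde g$ depending only on $d$, so they are uniform for $k\geq k_0$.

\item[(c)] $B_m=A_{m+1}B_m(1-A_{m-1})+O(\hbar^\infty)$ and $(1-A_{m+2})A_m=O(\hbar^\infty)$. For all the symbols involved, a derivative in $X$ costs at most $\theta^2/\tilde h$ and a derivative in momentum costs at most $\theta^{-1}$. After a dilation, this is the standard calculus with small parameter $\theta$. Symbols with disjoint supports therefore compose to $O(\theta^\infty)$.
\end{enumerate}

By Duhamel's formula and (a),
$$(1-A_m)\tilde v(\tau)=-i\int_0^\tau\mathcal U(\tau-\tau')B_m\tilde v(\tau')\,d\tau'+O(\hbar^\infty).$$
Apply $1-A_{m+2}$ and use (b) and (c). The numbers $e_m=\sup_\tau\|(1-A_m)\tilde v\|$ then satisfy
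$$e_{m+2}\leq C\tilde h\theta^{-3}e_{m-1}+O(\hbar^\infty)\leq C\theta\,e_{m-1}+O(\hbar^\infty).$$
Hence $e_{m-1}\leq\hbar^{2k}$ for some $m$ depending only on $k$ and $d$.

\subsection{Proof of Lemma~\ref{l:packet}}

For this $m$, the function $A_m\tilde v(\tau)$ is supported within $C\theta$ of the base point of $\rho(\tau)$. By Gronwall's lemma, that point is within $O(\eta_0)$ of the rescaled geodesic of $g$. Moreover $A_m\tilde v$ solves the rescaled Schr\"odinger equation of $g$, up to $O(\eta_0)$ in $L^2$.

Undo the rescaling and the normalization, and call $w_s$ its value at $\tau=1$, viewed as a function on $M$. It has the required support, and $\|w_s\|\leq C\|\varphi\|\leq1$. Duhamel's formula on $M$ gives $\|v_s-w_s\|\leq C\hbar^{-1}\eta_0$.

Finally, let $i=\lfloor k/2\rfloor$. Then $(1+P)^iv_s$ is bounded in $L^2$ by unitarity, and $(1+P)^iw_s$ is bounded because $A_m$ has a compactly supported symbol. By interpolation,
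$$\|v_s-w_s\|_+\leq C(\hbar^{-1}\eta_0)^{1-d/i}\leq\hbar^{(1-\eps/2)k}$$
for $k\geq k_0$ and small $\hbar$. \qed

\end{document}
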